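\documentclass[10pt]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\TC}{\mathsf{TC}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}
\title{Reversible Simulation of Correlated Random Variables: A Complete Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A memoryless source can be converted into any other at the ratio of their entropies, and the conversion can be undone with no loss of rate. We determine when this remains true for correlated sources held by two terminals that do not communicate. Once local randomness and the G\'acs--K\"orner common part are set aside, every source factors uniquely into \emph{prime} sources. We call the entropy of the common part, together with the average multiplicities of the primes, the \emph{content} of the source. We prove that the conversion rate equals the ratio of the mutual informations if and only if the two contents are proportional, and that this is also the exact condition for reversibility. The result holds for all finite sources. The condition is the same under the total variation distance, the R\'enyi divergences of orders in $(0,1]$, the normalized relative entropy, and Ornstein's $\bar d$-distance. In particular, when there is no common part, block codes achieve no reversible conversion beyond those achieved exactly by relabeling symbols and adding or discarding local noise. The classification extends to any number of terminals for sources of full support. It also gives a two-terminal counterpart of Ornstein's isomorphism theorem.
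\end{abstract}

\section{Introduction}

When can two terminals turn copies of one correlated pair $(X,Y)\sim P$ into copies of another pair $(U,V)\sim Q$, without communicating and without wasting anything? For one terminal the answer is ``always.'' The number of output symbols obtainable per input symbol is $H(P)/H(Q)$ under the total variation (TV) distance \cite{Han} and under the Bhattacharyya coefficient \cite{KH}. Yu and Tan \cite{YT} proved the same for the R\'enyi divergence of every order in $(0,1]$, and showed how the formula changes at higher orders. Thus, up to order one, every conversion is reversible and one number classifies all sources.

For two terminals, data processing bounds the conversion rate by the ratio $I(P)/I(Q)$ of the mutual informations. Two classical results describe what happens when one of the sources is a shared random bit.

\begin{enumerate}[leftmargin=*]
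\item Extraction: If $Q$ is a shared bit, G\'acs and K\"orner \cite{GK} and Witsenhausen \cite{Wit} showed that only the explicit common part of $X$ and $Y$ can be used. Its entropy is usually smaller than $I(P)$.
\item Synthesis: If $P$ is a shared bit, Wyner \cite{Wyner} showed that the cost of $Q$ is its common information, which is usually larger than $I(Q)$.
\end{enumerate}

These results show that most sources are not equivalent to shared bits. They do not say which sources are equivalent to \emph{each other}. Long block codes identify all single sources of equal entropy, and they might also identify many correlated sources that look different letter by letter. This paper settles the question.

Much of the work on non-interactive simulation concerns one copy of the target and unlimited copies of the source \cite{KA,GKS,Wang}. Monotones such as the maximal correlation and the hypercontractivity ribbon give necessary conditions for conversion. The work closest to ours concerns \emph{secure} non-interactive reductions \cite{KMN,ANPPPR,BMNP}. Those papers show that such reductions respect the spectrum of the source and are close to functions of few coordinates, and they find the secure rates for certain binary symmetric and erasure targets. We use their spectral idea in one step of our converse. The classification of correlated sources up to an entropy distance was taken up by Matveev and Portegies \cite{MP}, and reversible generating sets for entangled states were introduced in \cite{BPRST}. To our knowledge, no necessary and sufficient condition for reversibility between general correlated sources was known.

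\subsection{Main Contributions}

\begin{enumerate}[leftmargin=*]
\item We attach to each source an explicit invariant, its content, which records a unique factorization into primes. For all two-terminal sources, we prove that the bound $I(P)/I(Q)$ is attained if and only if the contents are proportional. Hence the content is a complete invariant for asymptotic interconversion. The converse requires only that the output be close to the target in average Hamming distance.
\item We prove the corresponding classification for $K$ terminals whenever every common part is shared by all terminals. This covers all sources of full support.
\item We classify i.i.d.\ pairs of processes without redundant symbols up to isomorphism by separate stationary codes.
\end{enumerate}

\subsection{Paper Outline}

The remainder of this section gives the definitions. Section~\ref{sec:main} states the main results and explains the proof. Sections~\ref{sec:case1} and \ref{sec:case2} treat two special cases. Section~\ref{sec:concl} lists open problems and gives the application to stationary codes. All proofs are in the appendices.

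\subsection{Notations and Information Distance Measures}

All alphabets are finite. A \emph{source} $P$ is the law of a $K$-tuple $\bX$, with one entry for each terminal $a\in[1:K]$. Symbols of probability zero are removed from each alphabet. When a terminal $a$ is fixed, $X$ denotes its entry and $Y$ the tuple of the other entries. We write $\bU=(U,V)$ in the same way for a target $Q$. Let $I_a(P):=I(X;Y)$. For $K=2$ this is written $I(P)$.

In the product $P\otimes Q$, each terminal holds its entries of independent samples of $P$ and $Q$. We write $P\cong Q$ if the sources differ by a relabeling of each alphabet. The total correlation of a family $(Z_i)$ is
\[
\TC((Z_i)):=\sum_iH(Z_i)-H((Z_i)).
\]
It does not increase when we drop some $Z_i$ or apply a function to each $Z_i$. It is at least the sum of the total correlations of any disjoint subfamilies.

For laws of $n$-sequences, $\bar d$ is the minimum over couplings of the expected fraction of positions that differ, and $D_\alpha$ is the R\'enyi divergence of order $\alpha$. We measure the error between the output law and $Q^n$ by any one of
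\begin{equation}\label{eq:measures}
\bar d,\quad \mathrm{TV},\quad \tfrac1nD_1(\cdot\|Q^n),\quad D_\alpha(\cdot\|Q^n),\ \alpha\in(0,1].
\end{equation}
If any of these tends to zero, then so does $\bar d$. This follows from maximal coupling, Pinsker's inequality for $D_\alpha$ \cite{EH}, and Marton's inequality $\bar d^{\,2}\le\frac1{2n}D_1(\cdot\|Q^n)$ \cite{Marton}. By Fano's inequality, $\bar d\to0$ implies that the entropy of the outputs of any set of terminals is within $o(n)$ of its value under $Q^n$.

\subsection{Problem Formulation and Result Summary}

Let $\bX^k\sim P^k$. In a \emph{code}, each terminal applies a random map to its own $k$ symbols and outputs $n=\lceil kR\rceil$ symbols. The terminals have unlimited independent local randomness. They have no communication and no common randomness other than what the source provides. The \emph{conversion rate} $R(P\to Q)$ is the supremum of the $R$ for which the error can be made to vanish as $k\to\infty$. Every statement below holds for each measure in \eqref{eq:measures}. Data processing gives
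\begin{equation}\label{eq:dpi}
R(P\to Q)\le \frac{I_a(P)}{I_a(Q)}\qquad\text{whenever }I_a(Q)>0.
\end{equation}
We call $P$ and $Q$ \emph{reversibly interconvertible} if
\[
R(P\to Q)\,R(Q\to P)=1.
\]
Table~\ref{tab} compares our results with the one-terminal theory.

\begin{table}[t]
\caption{Summary of results}\label{tab}
\centering
\begin{tabular}{|l|c|c|}
\hline
 & One terminal \cite{Han,YT} & Two terminals\\
\hline\hline
Upper bound on rate & $H(P)/H(Q)$ & $I(P)/I(Q)$\\
\hline
Bound attained & always & iff $m(P)\propto m(Q)$\\
\hline
Reversible & always & iff $m(P)\propto m(Q)$\\
\hline
Complete invariant & entropy & content $m$\\
\hline
\end{tabular}
\end{table}

\subsection{Prime Sources}

Two symbols $x,\tilde x$ of a terminal are \emph{twins} if $P_{Y|X=x}=P_{Y|X=\tilde x}$. A source is \emph{reduced} if no terminal has twins. Merging twins replaces each entry by its minimal sufficient statistic and gives a reduced source $P^\circ$. The sources $P$ and $P^\circ$ can be obtained from each other exactly, letter by letter, by local random maps.

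For each terminal, $\supp P$ is the edge set of a bipartite graph on the values of $X$ and $Y$. The connected components of this graph partition $\supp P$. We call $P$ \emph{regular} if the partition is the same for all terminals. \emph{Every two-terminal source is regular}, and so is every source of full support. For a regular source, the index $C$ of the component is known to all terminals; it is the G\'acs--K\"orner common part. The source is \emph{connected} if $C$ is constant. We write $P_c^\circ$ for the law of the reduced source given $C=c$. It is reduced and connected.

A source is \emph{trivial} if all its alphabets are singletons. A \emph{prime} is a nontrivial, reduced, connected source that is not isomorphic to a product of two nontrivial sources. A product is reduced and connected if and only if all its factors are.

\section{Reversible Distribution Conversion}\label{sec:main}

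\subsection{The Content of a Source}

\begin{thm}[Unique Factorization]\label{thm:ufd}
Every reduced connected source is isomorphic to a finite product of primes. The factors are unique up to order and isomorphism.
\end{thm}

\begin{rem}
This is a weighted relative of the unique factorization theorems for direct products of graphs and relational structures \cite{McKenzie}. We include a proof because it is the error-free case of our converse.
\end{rem}

Let $\mult_S(P)$ be the number of factors isomorphic to the prime $S$. The \emph{content} $m(P)$ of a regular source is the vector with coordinates
\begin{align*}
m_0(P)&:=H(C),\\
m_S(P)&:=\sum_c\Pr(C=c)\,\mult_S(P^\circ_c),
\end{align*}
where $S$ ranges over the isomorphism classes of primes. Only finitely many coordinates are nonzero, and
\begin{equation}\label{eq:Icontent}
I_a(P)=m_0(P)+\sum_Sm_S(P)\,I_a(S).
\end{equation}

\subsection{Conversion Rates}

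\begin{thm}[Two Terminals]\label{thm:two}
Let $P$ and $Q$ be two-terminal sources with $I(P),I(Q)>0$. The following are equivalent.
\begin{enumerate}
\item $R(P\to Q)=I(P)/I(Q)$.
\item $P$ and $Q$ are reversibly interconvertible.
\item $m(P)=r\,m(Q)$ for some $r>0$.
\end{enumerate}
In particular, $R(P\to Q)=R(Q\to P)=1$ if and only if $m(P)=m(Q)$.
\end{thm}

\begin{rem}
Statement 1) concerns one direction only. Thus a conversion that loses no mutual information can always be undone. If the contents are not proportional, every code loses a fraction of the mutual information that stays bounded away from zero as the error vanishes.
\end{rem}

\begin{rem}
Every dependent, connected pair of binary variables is prime. Hence there is a continuum of primes, and none of them can be traded reversibly for a product of others. The equivalence classes, which form a half-line for one terminal, span an infinite-dimensional cone for two.
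\end{rem}

\begin{thm}[$K$ Terminals]\label{thm:K}
Let $P$ and $Q$ be regular $K$-terminal sources, and let $r>0$ satisfy $I_a(P)=rI_a(Q)$ for every $a$. Then
\[
R(P\to Q)\ge r\quad\Longleftrightarrow\quad m(P)=r\,m(Q).
\]
Consequently, two regular sources whose reductions are nontrivial are reversibly interconvertible if and only if their contents are proportional.
\end{thm}

The last sentence follows from the first part. Indeed, by \eqref{eq:dpi}, reversibility forces $I_a(P)=rI_a(Q)$ for all $a$, with $r=R(P\to Q)$. Conversely, proportional contents give these equalities by \eqref{eq:Icontent}. Theorem~\ref{thm:two} follows in the same way.

The proofs of Theorems~\ref{thm:ufd} and \ref{thm:K} are in Appendices~\ref{app:ufd} and \ref{app:K}. For achievability, the terminals convert the common part by a one-terminal code and then rearrange the primes.

The converse shows that essentially nothing else is possible. A code that preserves mutual information computes approximate sufficient statistics. This forces almost every output letter to be close to a function of boundedly many input letters. Next we compare two log-likelihood ratios: that of the inputs, which is a sum over input letters, and that of the outputs, which is a sum over output letters. If they differed locally in many places, we could change the coupling of the inputs, keeping the marginals fixed, so that the outputs had more mutual information than the inputs. So the two sums agree locally. This gives an invertible \emph{linear} relation between functions of single input letters and functions of single output letters. Finally, an argument on the edges of polytopes shows that independent finite-valued variables related in this way split into common factors. Counting these factors gives the theorem.

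\section{Special Case 1: Shared Bits}\label{sec:case1}

A shared fair bit has $m_0=\log2$ and no prime content. Theorem~\ref{thm:two} therefore gives the following.

\begin{cor}
A two-terminal source with $I(P)>0$ can be converted to shared bits, or from shared bits, at the ratio of the mutual informations if and only if $X$ and $Y$ are conditionally independent given $C$.
\end{cor}

\begin{rem}
This is the known condition for the G\'acs--K\"orner or the Wyner common information to equal the mutual information \cite{GK,Wyner}. Theorem~\ref{thm:two} replaces the shared bit by an arbitrary source.
\end{rem}

\section{Special Case 2: Sources Without a Common Part}\label{sec:case2}

The content of a connected source is an integer vector. Proportional contents then have a rational ratio, and we obtain the following.

\begin{cor}\label{cor:conn}
Two connected sources with nontrivial reductions are reversibly interconvertible if and only if
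\[
(P^\circ)^{\otimes s}\cong(Q^\circ)^{\otimes t}
\]
for some positive integers $s,t$. In that case the conversions can be done with zero error.
\end{cor}

\begin{rem}
For connected sources, the condition is therefore also the same under the unnormalized R\'enyi divergence of every order in $(0,\infty]$, in either direction, and under the max-R\'enyi divergence of \cite{YT}. For one terminal, in contrast, orders above one give a different classification \cite{YT}.
\end{rem}

\begin{rem}
Let $X$ be uniform on four symbols and let $U\sim(\frac12,\frac18,\frac18,\frac18,\frac18)$. These are Meshalkin's distributions of equal entropy \cite{Mesh}. Obtain $Y$ and $V$ by erasing $X$ and $U$ with the same probability in $(0,1)$. The two pairs have the same marginal entropies, mutual information and maximal correlation. They are reduced, connected and not isomorphic. Hence the conversion rate is strictly below one in both directions.
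\end{rem}

\section{Concluding Remarks}\label{sec:concl}

We classified correlated sources under reversible non-interactive conversion. The common part behaves like a single source and is described by its entropy. The rest of the correlation is rigid.

\subsection{Open Problems}

We do not determine the rate when the contents are not proportional. We also do not know whether the classification survives when $o(k)$ bits of communication are allowed. For $K\ge3$, sources that are not regular, such as $(X,Y,X\oplus Y)$, are not covered.

\subsection{Applications}

Ornstein \cite{Orn} proved that i.i.d.\ processes of equal entropy are isomorphic. Call two i.i.d.\ pairs of processes, indexed by $\mathbb Z$, \emph{separately isomorphic} if there is an isomorphism of the form $(x,y)\mapsto(\phi(x),\psi(y))$. Here $\phi$ and $\psi$ are measurable, commute with the shift, and are invertible almost everywhere.

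\begin{thm}[Isomorphism of Pairs]\label{thm:iso}
Let $P$ and $Q$ be reduced two-terminal sources. The processes $P^{\mathbb Z}$ and $Q^{\mathbb Z}$ are separately isomorphic if and only if $m(P)=m(Q)$. If $P$ and $Q$ are connected, this happens only when $P\cong Q$.
\end{thm}

The proof is in Appendix~\ref{app:iso}.

\appendices

\section{Preliminaries for the Proofs}\label{app:pre}

\subsection{Round Trips}

Fix a terminal $a$. The operator
\[
(M_Ph)(x):=\E\big[\E[h(X)|Y]\,\big|\,X=x\big]
\]
is self-adjoint and positive semidefinite on $L^2(P_X)$. Its range is spanned by the functions $x\mapsto P_{Y|X}(y|x)$. So, \emph{if $P$ is reduced, the eigenfunctions of $M_P$ with positive eigenvalue separate the symbols of $X$.}

Let $(X,X')$ be the two ends of a Markov chain that makes $\ell$ round trips between $X$ and $Y$, with each consecutive pair distributed as $P$. We call $(X,X')$ the \emph{$\ell$-step pair}. Its transition operator is $M_P^\ell$, and
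\begin{equation}\label{eq:limit}
\lim_{\ell\to\infty}I(X;X')=H(C)
\end{equation}
for regular $P$. If $P$ is connected, the eigenvalue $1$ is simple, and the $\ell$-step pair has full support for all large $\ell$. For such $\ell$ define
\[
\Lambda_P(x,x'):=\log\frac{P_{XX'}(x,x')}{P_X(x)P_X(x')}.
\]
Let $\bar\Lambda_P$ be $\Lambda_P$ centered in each argument with respect to $P_X$. Let $L^a(P)$ be the span of the functions $\bar\Lambda_P(\cdot,x')$. These functions have mean zero. Since $\bar\Lambda_P$ is symmetric, the map
\begin{equation}\label{eq:onto}
\theta\mapsto\E[\bar\Lambda_P(\cdot,X)\theta(X)]
\end{equation}
sends $L^a(P)$ onto itself.

\emph{If $P$ is reduced and connected, $L^a(P)$ separates the symbols of $X$.} Indeed, if $\bar\Lambda_P(x,\cdot)=\bar\Lambda_P(\tilde x,\cdot)$, then the $\ell$-step transition laws from $x$ and $\tilde x$ are proportional, hence equal. Every function in the range of $M_P^\ell$, which is the range of $M_P$, then agrees at $x$ and $\tilde x$. So $x=\tilde x$.

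\subsection{Functions of Low Degree}

On a product probability space, write $h=h^{\le d}+h^{>d}$ for the orthogonal (Efron--Stein) decomposition by degree. We use hypercontractivity in the following form \cite[Ch.~10]{OD}: if every atom of every factor has probability at least $p$, then $\|g^{\le d}\|_2\le C\|g\|_{4/3}$, with $C$ depending only on $p$ and $d$. The next lemma is a version of the Kindler--Safra theorem \cite{KS}.

\begin{lem}\label{lem:junta}
Let $A\subset\mathbb R$ be finite. There are $d_1$ and $C$, depending only on $A,p,d$, with the following property. Every $A$-valued function $h$ on such a product space agrees with a function of at most $d_1$ coordinates, except with probability $C\|h^{>d}\|_2^2$.
\end{lem}

\begin{IEEEproof}
Let $\epsilon=\|h^{>d}\|_2^2$, and let $\eta$ be the smallest gap in $A$. For a set $F$ of coordinates, let $Z^F$ be the point $Z$ with the coordinates in $F$ resampled. Put $g=h(Z)-h(Z^F)$ and $q(F)=\Pr(g\ne0)$. On the doubled product space, $\|g^{>d}\|_2^2\le4\epsilon$. Hence
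\[
\eta^2q(F)\le\|g\|_2^2\le C_0\,q(F)^{3/2}+4\epsilon .
\]
So there are constants $C_1,c_1>0$ such that, for every $F$, either $q(F)\le C_1\epsilon$ or $q(F)\ge c_1$. We may assume $2C_1\epsilon<c_1$ and $16\epsilon\le\eta^2c_1$, since otherwise the claim holds for large $C$.

Let $J=\{j:q(\{j\})\ge c_1\}$. For $j\in J$,
\[
\|h^{\le d}(Z)-h^{\le d}(Z^{\{j\}})\|_2\ge\eta\sqrt{c_1}-2\sqrt\epsilon\ge\eta\sqrt{c_1}/2 .
\]
The squares of these norms sum to at most $2d\|h\|_2^2$, so $|J|$ is bounded. Now add the coordinates outside $J$ to $F$ one at a time. Since $q(F\cup\{j\})\le q(F)+q(\{j\})\le 2C_1\epsilon<c_1$, the bound $q(F)\le C_1\epsilon$ persists. Thus $q(J^c)\le C_1\epsilon$. Fixing the resampled values completes the proof.
\end{IEEEproof}

\subsection{Local Systems}

A \emph{local system} consists of finitely many independent \emph{inputs} $\bX_j\sim P_j$ and finitely many \emph{outputs} $\bU_i\sim Q_i$, such that:
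\begin{itemize}
\item all $P_j$ and $Q_i$ are reduced and connected;
\item each output has a set $J_i$ of inputs, and the $a$-th entry of $\bU_i$ is a function $f_i^a$ of the $a$-th entries of $(\bX_j)_{j\in J_i}$.
\end{itemize}
Join $i$ to $j$ when $j\in J_i$, and let $N_j=\{i:j\in J_i\}$. Distances refer to this bipartite graph.

Fix $\ell$ so that all the $\ell$-step pairs have full support. For a terminal $a$ and two input sequences $x,x'$ of that terminal, define
\[
\Delta^a(x,x'):=\sum_j\Lambda_{P_j}(x_j,x'_j)-\sum_i\Lambda_{Q_i}\big(f_i^a(x),f_i^a(x')\big).
\]
An ordered pair $(j,j')$, possibly with $j=j'$, is a \emph{defect for $a$} if
\[
\Delta^a(x,x')-\Delta^a(\tilde x,x')-\Delta^a(x,\tilde x')+\Delta^a(\tilde x,\tilde x')\ne0
\]
for some $x,\tilde x$ that differ only at $j$ and some $x',\tilde x'$ that differ only at $j'$. This is possible only if $j=j'$ or some $J_i$ contains both.

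Let $\pi^a$ be the product over $j$ of the laws of the $\ell$-step pairs of $P_j$ for terminal $a$.

\begin{lem}[Few Defects]\label{lem:defects}
Suppose all $P_j,Q_i$ belong to a fixed finite list and the graph has degrees at most $d_2$. There is a constant $C$, depending only on the list, $d_2$ and $\ell$, such that the number of defects for $a$ is at most
\[
C\big(\E_{\pi^a}\Delta^a+2\,\TC((\bU_i))\big).
\]
In particular, this expression is nonnegative.
\end{lem}

\begin{IEEEproof}
Drop the index $a$, and put $\tau=\TC((\bU_i))$. Let $(X,X')$ have any law $\pi'$ with the same two marginals as $\pi$. Put $U=(f_i(X))_i$ and $U'=(f_i(X'))_i$. Then
\begin{align*}
I(X;X')&=D_1(\pi'\|\pi)+\E_{\pi'}\sum_j\Lambda_{P_j},\\
I(U;U')&\ge\sum_iI(U_i;U_i')-2\tau\ \ge\ \E_{\pi'}\sum_i\Lambda_{Q_i}-2\tau .
\end{align*}
The second line uses $H(U)=H(U')\ge\sum_iH(U_i)-\tau$, the subadditivity of $H(U,U')$, and the nonnegativity of relative entropy. Data processing now gives
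\begin{equation}\label{eq:gain}
\E_\pi\Delta-\E_{\pi'}\Delta-D_1(\pi'\|\pi)\le\E_\pi\Delta+2\tau .
\end{equation}
We construct $\pi'$ for which the left side is at least a constant times the number of defects.

The \emph{window} of a defect $(j,j')$ is the set $\omega=\{j,j'\}$. Since degrees are bounded, we can greedily select a constant fraction of the defects so that their windows are disjoint and no $J_i$ meets two of them. Draw $(X,X')$ outside the selected windows according to $\pi$. Given these values,
\[
\Delta=\mathrm{const}+\sum_\omega\Delta_\omega(x_\omega,x'_\omega).
\]
Here $\Delta_\omega$ collects the terms that involve $\omega$. It depends on boundedly many outside coordinates.

The law $\pi$ has full support. So, with probability bounded below, the outside coordinates take values for which $\Delta_\omega$ has a nonzero mixed difference on some $2\times2$ rectangle. In that case, modify the law of $(X_\omega,X'_\omega)$ by adding a small mass to two opposite corners of the rectangle and removing it from the other two. This preserves both marginals. With the right sign, it lowers $\E\Delta_\omega$ to first order and costs relative entropy only to second order. Only finitely many local situations occur, so the net gain is at least a positive constant.

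Do this conditionally independently in all selected windows. The resulting $\pi'$ has the same marginals as $\pi$, and the gains add up. The lemma follows from \eqref{eq:gain}.
\end{IEEEproof}

Call an input $j$ \emph{clean} if both of the following hold:
\begin{itemize}
\item no defect, for any terminal, involves an input within distance $2$ of $j$;
\item the outputs within distance $3$ of $j$ are mutually independent.
\end{itemize}

\begin{lem}[Common Refinement]\label{lem:refine}
There are sources $S_{ij}$, for clean $j$ and $i\in N_j$, such that
\begin{align*}
P_j&\cong\bigotimes_{i\in N_j}S_{ij}&&\text{if $j$ is clean},\\
Q_i&\cong\bigotimes_{j\in J_i}S_{ij}&&\text{if every $j\in J_i$ is clean}.
\end{align*}
\end{lem}

\begin{IEEEproof}
We work in the $L^2$ space of the inputs. Let $L_j^a$ be $L^a(P_j)$ evaluated at the $a$-th entry of $\bX_j$. Let $G_i^a$ be $L^a(Q_i)$ evaluated at the $a$-th entry of $\bU_i$. Put $L_j=\sum_aL_j^a$ and $G_i=\sum_aG_i^a$. The spaces $L_j$ are mutually orthogonal, and independent outputs have orthogonal spaces $G_i$. Fix a clean $j$, and let $F$ be the set of inputs within distance $2$ of $j$.

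\emph{1) Linear relations.} Fix $a$, and let $\bar\Delta$ be $\Delta^a$ with every $\Lambda$ replaced by $\bar\Lambda$. It has the same mixed differences as $\Delta^a$, and it is centered in each argument. Let $X'$ be the input sequence of terminal $a$, and let $\theta(X')$ be a mean-zero function of its coordinates in $F$.

No defect involves $F$. Changing one coordinate at a time, we see that $\bar\Delta(x,x')-\bar\Delta(\tilde x,x')$ does not depend on $x'_F$, for any $x,\tilde x$. Hence $\E[\bar\Delta(x,X')\theta(X')]$ does not depend on $x$. It is also centered, so
\begin{equation}\label{eq:zero}
\E[\bar\Delta(x,X')\theta(X')]=0\qquad\text{for all }x.
\end{equation}

Take $\theta\in L^a_{j'}$ with $j'\in F$. By independence, only the term of $j'$ and the terms of $i\in N_{j'}$ survive in \eqref{eq:zero}. By the surjectivity of \eqref{eq:onto},
\begin{equation}\label{eq:LG}
L^a_{j'}\subseteq\sum_{i\in N_{j'}}G_i^a\qquad(j'\in F).
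\end{equation}
Next take $\theta\in G_i^a$ with $i\in N_j$. Every other output is independent of $\bU_i$: either it shares no input with $i$, or it lies within distance $3$ of $j$. So only the term of $i$ and the terms of $j'\in J_i$ survive, and
\begin{equation}\label{eq:GL}
G_i^a\subseteq\sum_{j'\in J_i}L^a_{j'}\qquad(i\in N_j).
\end{equation}

\emph{2) Splitting of $L_j$.} We claim that
\begin{equation}\label{eq:split}
L_j=\bigoplus_{i\in N_j}(L_j\cap G_i).
\end{equation}
For each letter $z\in\supp P_j$, let $\xi(z)\in L_j$ represent evaluation at $z$, so that $\langle\xi(z),h\rangle=h(z)$ for $h\in L_j$. No nonzero element of $L_j$ is constant. Hence the points $\xi(z)$ affinely span $L_j$, and the edge directions of their convex hull span $L_j$. It suffices to show that each edge direction $v$ lies in a single $G_i$.

Choose $h_j\in L_j$ whose maximizers are exactly the letters $z$ with $\xi(z)$ on that edge. For $j'\in F\setminus\{j\}$, choose $h_{j'}\in L_{j'}$ with a unique maximizer; this is possible because $L_{j'}$ separates letters. By \eqref{eq:LG},
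\[
\sum_{j'\in F}h_{j'}=\sum_ig_i,\qquad g_i\in G_i,
\]
where $i$ ranges over the outputs within distance $3$ of $j$. Let $\mathcal E$ be the event that this sum takes its maximum value. The outputs involved are independent, so $\mathcal E$ is the event that every $g_i$ is maximal. They are therefore still independent given $\mathcal E$.

On $\mathcal E$, the inputs in $F\setminus\{j\}$ are constant. Also $\xi(\bX_j)=\xi_0+sv$, where the real random variable $s$ is not constant. By \eqref{eq:GL}, each $g\in G_i$ with $i\in N_j$ equals $\mathrm{const}+s\langle v,g\rangle$ on $\mathcal E$. Thus, if $v$ is not orthogonal to $G_i$, then $s$ is a function of $\bU_i$ on $\mathcal E$. By independence, this can happen for at most one $i\in N_j$. By \eqref{eq:LG}, $v$ lies in the orthogonal sum of these $G_i$, so it lies in one of them. This proves \eqref{eq:split}.

\emph{3) The factors.} Put $L^a_{ij}=L_j^a\cap G_i^a$. Let $h\in L_j^a$, and write $h=\sum_{i\in N_j}g_i$ with $g_i\in G_i^a$, by \eqref{eq:LG}. This decomposition is orthogonal, so \eqref{eq:split} gives $g_i\in L_j$. Then \eqref{eq:GL} gives $g_i\in L_j^a$. Hence
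\begin{equation}\label{eq:final1}
L_j^a=\bigoplus_{i\in N_j}L^a_{ij}.
\end{equation}
If every $j\in J_i$ is clean, substitute \eqref{eq:final1} into \eqref{eq:GL} and project onto $G_i$. This gives
\begin{equation}\label{eq:final2}
G_i^a=\bigoplus_{j\in J_i}L^a_{ij}.
\end{equation}

Let $Z_{ij}^a$ be the random vector formed by a basis of $L^a_{ij}$, and let $S_{ij}$ be the law of $\mathbf Z_{ij}=(Z_{ij}^a)_a$. The vector $Z^a_{ij}$ is a function of the $a$-th entry of $\bX_j$, and also of the $a$-th entry of $\bU_i$. Since $L^a(P_j)$ separates symbols, \eqref{eq:final1} shows that the $a$-th entry of $\bX_j$ is a relabeling of $(Z_{ij}^a)_{i\in N_j}$. The tuples $\mathbf Z_{ij}$, $i\in N_j$, are independent, being functions of independent outputs. This is the first isomorphism. The second follows in the same way from \eqref{eq:final2} and the independence of the inputs.
\end{IEEEproof}

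\begin{rem}
Part 2) is a local, finite-valued form of the uniqueness of decompositions into independent subspaces; compare \cite{GT}.
\end{rem}

\section{Proof of Theorem \ref{thm:ufd}}\label{app:ufd}

A factorization exists by induction on the sum of the logarithms of the alphabet sizes. Suppose $\bigotimes_jP_j\cong\bigotimes_iQ_i$, with all factors prime. The isomorphism defines a local system in which each $J_i$ contains all inputs and the outputs are independent. Both sums in $\Delta^a$ equal the function $\Lambda$ of the whole source, so $\Delta^a=0$ and every input is clean. In Lemma~\ref{lem:refine}, primality leaves exactly one nontrivial $S_{ij}$ for each $j$, and exactly one for each $i$. This matches the $P_j$ with the $Q_i$.

\section{Proof of Theorem \ref{thm:K}}\label{app:K}

We may assume that $P$ and $Q$ are reduced. Let $C$ and $B$ be their common parts.

\subsection{Achievability}

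Suppose $m(P)=r\,m(Q)$, and let $R<r$. All terminals know $C^k$, and $H(C)=rH(B)$. They apply one deterministic map to $C^k$ and obtain a sequence $\hat B^n$ whose law is exponentially close in TV to $Q_B^n$. If $H(B)=0$ this is trivial. Otherwise, use the inverse-transform map between typical sets \cite{Han,YT}. A typical input has probability at most $e^{-k(H(C)-\epsilon)}$, and there are at most $e^{n(H(B)+\epsilon)}$ typical outputs, so the rounding error is exponentially small.

Given $C^k$, the source is a product of independent primes whose positions all terminals know. There are $\sum_j\mult_S(P_{C_j})$ copies of each prime $S$. The terminals need $\sum_i\mult_S(Q_{\hat B_i})$ copies to assemble $\bigotimes_iQ_{\hat B_i}$. Since $R<r$, the supply is sufficient except with exponentially small probability. On failure, which all terminals detect, they output a fixed sequence in $\supp Q^n$.

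The output lies in $\supp Q^n$, and its TV error is exponentially small. Hence $D_1(\cdot\|Q^n)\to0$, and all the measures in \eqref{eq:measures} vanish.

\subsection{Converse}

Suppose $R(P\to Q)\ge r$. By a diagonal argument, there is a sequence of codes with $n/k\to r$ and $\bar d\to0$. All estimates below are along this sequence, and all constants are independent of $n$. We write $T=C^k$. Given $T=t$, the inputs are independent, with the reduced connected laws $P_{t_j}$.

\emph{Step 1: Sufficiency.} Fix a terminal. Then $U^n-X^k-Y^k-V^n$ is a Markov chain, and by hypothesis
\begin{equation}\label{eq:MI}
I(U^n;V^n)=I(X^k;Y^k)+o(n).
\end{equation}
It follows that $I(X^k;Y^k|U^n)=o(n)$. With $W_j=(U^n,X^{j-1})$, the chain rule gives $\sum_jI(X_j;Y_j|W_j)=o(n)$, and $W_j-X_j-Y_j$ is a Markov chain.

Because $P$ is reduced, the channel $P_{Y|X}$ has zero mutual information only when its input is constant. By compactness, for each $\epsilon>0$ there is $C_\epsilon$ such that the input entropy is at most $\epsilon$ plus $C_\epsilon$ times the mutual information, for every input law. Summing over $j$ gives
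\begin{equation}\label{eq:inv}
H(X^k|U^n)=o(n).
\end{equation}

Next,
\begin{align*}
\sum_iH(V_i|X^k)&\ge H(V^n|X^k)\ge H(V^n)-I(X^k;Y^k)\\
&=nH_Q(V|U)+o(n).
\end{align*}
Also $\sum_iH(V_i|U_i)=nH_Q(V|U)+o(n)$, because the law of $\bU_i$ tends to $Q$ on average over $i$. Hence $\sum_iI(V_i;X^k|U_i)=o(n)$. The same argument gives $\sum_iI(U_i;Y^k|V_i)=o(n)$. By Pinsker's inequality,
\begin{equation}\label{eq:secure}
\begin{split}
&\sum_i\E\,\mathrm{TV}\big(P_{V_i|X^k},\,Q_{V|U}(\cdot|U_i)\big)=o(n),\\
&\sum_i\E\,\mathrm{TV}\big(P_{U_i|Y^k},\,Q_{U|V}(\cdot|V_i)\big)=o(n).
\end{split}
\end{equation}
Conditional laws given values outside the support of $Q$ may be chosen arbitrarily.

\emph{Step 2: The code is local.} Write $A_i\approx A_i'$ if $\sum_i\E(A_i-A_i')^2=o(n)$. Let $M_Q\varphi=\mu\varphi$ with $\mu>0$. Put $h_i=\E[\varphi(U_i)|X^k]$ and $M=M_{P^k}$. Using both lines of \eqref{eq:secure},
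\[
Mh_i=\E\big[\E[\varphi(U_i)|Y^k]\,\big|\,X^k\big]\approx\mu\,\varphi(U_i).
\]
The left side is a function of $X^k$, so $\varphi(U_i)\approx h_i$ and $Mh_i\approx\mu h_i$. Finitely many such $\varphi$ separate the symbols of $U$. Hence there are functions $\tilde f_i$ with $\sum_i\Pr(U_i\ne\tilde f_i(X^k))=o(n)$.

Given $T=t$, the operator $M$ is the tensor product of the $M_{P_{t_j}}$. Their eigenvalues on mean-zero functions are at most some $\lambda<1$. Choose $d$ with $\lambda^{d+1}\le\mu/2$. Then, given $T=t$,
\[
\|h_i^{>d}\|_2\le(2/\mu)\|Mh_i-\mu h_i\|_2 .
\]
So the part of $\varphi(\tilde f_i)$ of degree above $d$ is small on average over $i$ and $t$. Apply Lemma~\ref{lem:junta} for each $i$, $t$, $\varphi$ and terminal. After changing $o(n)$ output letters in expectation, we may assume the following:

\begin{quote}
Given $T=t$, each entry of $\bU_i$ is a deterministic function of that terminal's inputs in a set $J_i=J_i(t)$ of size at most a constant $d_1$.
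\end{quote}

All terminals know $T$, so this is again a code with $\bar d\to0$, and Step 1 applies to it. We take $J_i$ minimal. Thus each $j\in J_i$ affects at least one entry of $\bU_i$.

Call $i$ \emph{good for $t$} if, given $T=t$, we have $\bU_i\in\supp Q$ and, for every terminal,
\begin{equation}\label{eq:good}
P_{V_i|X^k}=Q_{V|U}(\cdot|U_i),\qquad P_{U_i|Y^k}=Q_{U|V}(\cdot|V_i).
\end{equation}
Given $t$, only finitely many local situations are possible. So each conditional error in \eqref{eq:secure}, and the conditional probability that $\bU_i\notin\supp Q$, is either zero or at least a constant. Hence the expected number of indices that are not good is $o(n)$.

For good $i$, \eqref{eq:good} shows that the law of $\bU_i$ given $t$ is a mixture of the components $Q_b$. The component index is a function of $X^k$ and also of $Y^k$. The source is connected given $t$, so this index is a constant $b_i(t)$. Therefore $\bU_i\sim Q_{b_i(t)}$ given $t$. Since $\bar d\to0$,
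\begin{equation}\label{eq:freq}
\E\,\#\{\text{good }i:\ b_i(T)=b\}=nQ_B(b)+o(n).
\end{equation}

\emph{Step 3: The common part and independence.} The code is now deterministic. By \eqref{eq:inv}, the inputs and the outputs of any set of terminals have the same entropy up to $o(n)$. So each of $H_P(X)$, $H_P(Y)$ and $H_P(X,Y)$ is $r$ times the corresponding entropy under $Q$.

Fix a terminal and $\ell$. Run $\ell$ round trips of $P^k$, and apply the code to every term of this chain. The entropy of the input chain is
\[
k\big[H_P(X)+\ell H_P(Y|X)+\ell H_P(X|Y)\big].
\]
By \eqref{eq:inv}, the output chain has the same entropy up to $o(n)$. This is $n$ times the entropy of the $\ell$ round trips of $Q$, up to $o(n)$. By \eqref{eq:good} and \eqref{eq:freq}, the law of the $i$-th letter of the output chain, averaged over $i$, tends to the law of those round trips.

Let $(X^k,X'^k)$ and $(U^n,U'^n)$ be the ends of the two chains. Subadditivity and concavity of entropy bound the entropy of $(U^n,U'^n)$ by $n$ times its value for $Q$, up to $o(n)$. The same holds for the conditional entropy of the rest of the output chain given its ends. The two quantities add up to the entropy of the output chain, so both bounds are tight. Thus
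\begin{equation}\label{eq:pairent}
H(U^n,U'^n)=nH_Q(U,U')+o(n).
\end{equation}
The left side also equals $kH_P(X,X')+o(n)$, by \eqref{eq:inv}. Consequently,
\begin{equation}\label{eq:pairMI}
I_P(X;X')=r\,I_Q(U;U')\qquad\text{for every }\ell .
\end{equation}
Letting $\ell\to\infty$ and using \eqref{eq:limit},
\begin{equation}\label{eq:m0}
m_0(P)=r\,m_0(Q).
\end{equation}

From now on, fix $\ell$ so that the $\ell$-step pairs of all components of $P$ and $Q$ have full support. Let $Z_i$ denote either $\bU_i$ or $(U_i,U_i')$, and let $Z$ be the corresponding variable under $Q$. By \eqref{eq:freq},
\[
\sum_iH(Z_i|T)=nH_Q(Z|B)+o(n).
\]
By $\bar d\to0$ or \eqref{eq:pairent}, together with \eqref{eq:m0},
\[
H(Z^n|T)\ge H(Z^n)-H(T)=nH_Q(Z|B)+o(n).
\]
Let $\gamma(t)$ be the sum of the total correlations, given $T=t$, of $(\bU_i)_i$ and of the $K$ families $((U_i,U_i'))_i$, one for each terminal. We have shown that
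\begin{equation}\label{eq:gamma}
\E\,\gamma(T)=o(n).
\end{equation}

\emph{Step 4: Degrees are bounded.} Condition on $T=t$. Let $i$ be good and $j\in J_i$. Take a terminal whose function $U_i=f_i(X^k)$ depends on $X_j$. We claim that
\begin{equation}\label{eq:dep}
I(U_i,U_i';X_j,X_j')\ge c
\end{equation}
for a constant $c>0$.

Some eigenfunction $\varphi$ of $M_Q$ with eigenvalue $\mu>0$ makes $h=\varphi\circ f_i$ depend on $X_j$. By \eqref{eq:good}, $Mh=\mu h$. Write $M=M_{P_{t_j}}\otimes M'$, and expand
\[
h=\sum_se_s(X_j)\,h_s
\]
in an orthonormal eigenbasis $(e_s)$ of $M_{P_{t_j}}$ with $e_0=1$. The $h_s$ are functions of the other inputs. Some $h_s$ with $s\ne0$ is nonzero. Since $\mu>0$, it is an eigenfunction of $M'$ with positive eigenvalue. Now
\begin{multline*}
\E[\varphi(U_i)\varphi(U_i')\,|\,X_j=x,X_j'=x']\\
=\sum_{s,s'}e_s(x)e_{s'}(x')\langle h_s,(M')^\ell h_{s'}\rangle .
\end{multline*}
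The coefficient with index $(s,s)$ is positive, so this function is not constant. The pair $(X_j,X'_j)$ has full support, so the mutual information in \eqref{eq:dep} is positive. Finitely many local situations occur, and the claim follows.

Call $j$ \emph{heavy} if it belongs to $J_i$ for more than $d_2$ good indices $i$. Let $N$ be the number of good $i$ for which $J_i$ contains a heavy input. There are at most $d_1N/d_2$ heavy inputs. Assign each of these $N$ indices to one heavy input $j\in J_i$ and one terminal for which \eqref{eq:dep} holds. For the group $\mathcal A$ assigned to a given input and terminal,
\[
c\,|\mathcal A|\le H(X_j,X_j')+\TC\big(((U_i,U_i'))_{i\in\mathcal A}\big).
\]
Summing over the groups gives $cN\le C_2d_1N/d_2+\gamma(t)$, where $C_2$ depends only on $K$ and the alphabets. Choose a constant $d_2\ge d_1$ with $C_2d_1/d_2\le c/2$. Then $N\le2\gamma(t)/c$.

Discard these $N$ indices and the indices that are not good. By \eqref{eq:gamma}, only $o(n)$ outputs are discarded in expectation, so \eqref{eq:freq} holds for the retained ones. For each $t$, the inputs and the retained outputs form a local system with degrees at most $d_2$.

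\emph{Step 5: Almost all inputs are clean.} In this system, $\pi^a$ is the law of $(X^k,X'^k)$ given $t$. By \eqref{eq:good}, each retained $(U_i,U_i')$ is an $\ell$-step pair of $Q_{b_i(t)}$. Hence the average of $\E_{\pi^a}\Delta^a$ over $t$ is
\[
k\big[I_P(X;X')-H(C)\big]-n\big[I_Q(U;U')-H(B)\big]+o(n).
\]
This is $o(n)$ by \eqref{eq:pairMI} and \eqref{eq:m0}. By Lemma~\ref{lem:defects} and \eqref{eq:gamma}, the expected number of defects is $o(n)$.

Now consider the inputs $j$ for which the outputs within distance $3$ are not mutually independent. Each such family of outputs has total correlation at least a constant, again by finiteness. Since degrees are bounded, we can select a constant fraction of these inputs so that their families are disjoint. So their number is at most a constant times $\gamma(t)$. Altogether, the expected number of inputs that are not clean is $o(n)$.

\emph{Step 6: Counting primes.} Fix a prime $S$. By Theorem~\ref{thm:ufd}, $\mult_S$ is additive under products. By Lemma~\ref{lem:refine} and the degree bound, both
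\[
\sum_j\mult_S(P_{t_j})\quad\text{and}\quad\sum_{i\text{ retained}}\mult_S(Q_{b_i(t)})
\]
differ from
\[
\sum_{j\text{ clean}}\ \sum_{i\in N_j}\mult_S(S_{ij})
\]
by at most a constant times the number of inputs that are not clean. Averaging over $t$ and using \eqref{eq:freq},
\[
k\,m_S(P)=n\,m_S(Q)+o(n).
\]
Together with \eqref{eq:m0}, this proves $m(P)=r\,m(Q)$.

\section{Proof of Theorem \ref{thm:iso}}\label{app:iso}

\emph{Necessity:} A stationary code can be approximated, with arbitrarily small error probability per letter, by a sliding-window code. Applying such codes to a block of length $k$ shows that $R(P\to Q)\ge1$ and $R(Q\to P)\ge1$ under $\bar d$. Hence $I(P)=I(Q)$ by \eqref{eq:dpi}. Theorem~\ref{thm:K} with $r=1$ gives $m(P)=m(Q)$.

\emph{Sufficiency:} Suppose $m(P)=m(Q)$. If $m_0=0$, then $P\cong Q$ by the definition of the content; this also proves the last assertion of the theorem. Otherwise, the two common-part processes have equal entropy. By Ornstein's theorem \cite{Orn}, an isomorphism maps $C^{\mathbb Z}$ to $B^{\mathbb Z}$, and both terminals can apply it.

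Fix a prime $S$. At time $j$ there are $\mult_S(P_{C_j})$ copies of $S$ in the source, and $\mult_S(Q_{B_j})$ slots for $S$ in the target. These counts are functions of one ergodic process and have the same mean. By Hopf's lemma \cite{KM}, sets of equal measure in an ergodic measure-preserving equivalence relation can be matched measurably within its classes. This gives a shift-equivariant bijection between copies and slots that depends only on $C^{\mathbb Z}$.

Each terminal moves its entry of every copy to the assigned slot. Given the common parts, the copies are independent, so the output has law $Q^{\mathbb Z}$. Each terminal can invert its own map.

\end{document}
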